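\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\ve}{\varepsilon}

\title[Singularities of the flow with a general free boundary]{Finite time singularities of the harmonic map flow with a general free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the harmonic map flow with free boundary
\[
u_t=\Delta u\ \text{ in } M\times(0,T),\qquad u\in\Sigma,\quad \partial_\nu u\perp T_u\Sigma\ \text{ on }\partial M\times(0,T),
\]
where $M$ is any compact surface with boundary, or the half-plane, and $\Sigma$ is a closed submanifold of $\R^n$. Sire, Wei and Zheng constructed finite time singularities when $M$ is the half-plane and $\Sigma$ is the round circle. We prove that for every $M$ and every $\Sigma$ which is not simply connected, an open set of smooth initial data blows up in finite time, near prescribed boundary points. For simply connected $\Sigma$ we obtain blow-up under an area condition. This condition holds for round spheres, for pinched convex hypersurfaces, and whenever $\Sigma$ supports only countably many minimal discs. In all these cases the question of Chen and Lin has an affirmative answer on every smooth bounded planar domain.
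\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Riemannian manifold with boundary, and let $\Sigma$ be a closed submanifold of another Riemannian manifold $N$. Critical points of
\[
E(u)=E(u;M)=\frac12\int_M|\nabla u|^2
\]
among maps $u:M\to N$ with $u(\partial M)\subset\Sigma$ are called harmonic maps with free boundary; see \cite{Baldes,GJ}. One way to find them is to follow the gradient flow of $E$. Hamilton \cite{Hamilton} obtained global smooth solutions under curvature assumptions. Ma \cite{Ma} studied global weak solutions with finitely many singular points when $\dim M=2$, and Struwe \cite{Struwe} treated higher dimensions. The local theory of regular solutions was developed by Chen and Lin \cite{CL}. What happens at a singularity, if one occurs, has been analysed by Jost, Liu and Zhu \cite{JLZ} and recently by Das, Hyder and Sire \cite{DHS}.

Chen and Lin produced finite time singularities in higher dimensions. They asked \cite[Remark 4.9]{CL} whether these also occur when $M$ is a planar domain, $N=\R^n$ and $\Sigma$ is a compact submanifold. Sire, Wei and Zheng \cite{SWZ} gave the first example, for $M=\R^2_+$ and $\Sigma=\mathbb S^1\subset\R^2$. They construct particular solutions which blow up at given points, at the scale $(T-t)/|\log(T-t)|^2$. Their proof uses the gluing method of D\'avila, del Pino and Wei \cite{DDW}, and depends on the explicit form and the nondegeneracy of the bubble. A related construction for a curved target $N$ is in \cite{LSWZ}. We know of no earlier two-dimensional example with $N=\R^n$ for a bounded domain or for another $\Sigma$, nor of a stability result.

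In this paper $M$ is a compact Riemannian surface with smooth nonempty boundary, or $M=\R^2_+$, and $\Sigma\subset\R^n$ is a closed connected smooth submanifold of positive dimension. The flow is
\begin{equation}\label{flow}
\begin{cases}
u_t=\Delta u&\text{in }M\times(0,T),\\
u\in\Sigma,\quad \partial_\nu u\perp T_u\Sigma&\text{on }\partial M\times(0,T),\\
u(\cdot,0)=u_0&\text{in }M.
\end{cases}
\end{equation}
A datum $u_0$ is \emph{admissible} if it is smooth, satisfies both boundary conditions, and is constant outside a compact set. A \emph{solution on $[0,T]$} is bounded and continuous, is smooth up to $\partial M$ for $0<t\le T$, and has $\nabla u\in C([0,T];L^2)$. Let $T_{\max}(u_0)$ be the supremum of the times $T$ for which a solution exists. By the local theory \cite{CL,Ma}, $T_{\max}>0$, and $T_{\max}<\infty$ means that $\|\nabla u(t)\|_\infty$ becomes unbounded. A \emph{weak continuation} of a solution is a bounded extension to all times which has energy at most $E(u_0)$ and solves \eqref{flow} smoothly off finitely many points of $\partial M\times(0,\infty)$.

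A \emph{free boundary disc} is a nonconstant stationary solution $\omega$ on the closed unit disc $\overline\D$. It is a branched minimal disc, and $E(\omega)$ is its area. We will use the following result.

\begin{prop}[{\cite[Theorem 1.1]{JLZ}}]\label{p:JLZ}
Let $v_j:\overline\D\to\R^n$ be smooth maps which satisfy the boundary conditions in \eqref{flow}, with $\|v_j\|_\infty+E(v_j)+\|\Delta v_j\|_{L^2}$ bounded. Then, along a subsequence:
\begin{enumerate}
\item[(i)] off a finite set $S\subset\partial\D$, the $v_j$ are locally bounded in $W^{2,2}$ and converge locally uniformly to a map $v\in W^{2,2}(\D)$;
\item[(ii)] there are finitely many free boundary discs $\omega_l$, at least one if $S\neq\emptyset$, such that $E(v_j)\to E(v)+\sum_lE(\omega_l)$ and the union of the images of $v$ and of the $\omega_l$ is connected.
\end{enumerate}
\end{prop}

The result is stated in \cite{JLZ} for a compact target, which we take to be a large flat torus. Part (i) rests on a local estimate \cite[Section 4]{JLZ} and holds equally on half-discs.

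If $\pi_1(\Sigma)\ne0$, let $W_1$ be the infimum of $E(\alpha)$ over smooth maps $\alpha:\overline\D\to\R^n$ whose boundary values form a noncontractible loop in $\Sigma$. Our main result is

\begin{theorem}\label{t:1}
Assume that $\Sigma$ is not simply connected. Let $q_1,\dots,q_k\in\partial M$ be distinct points and let $\ve>0$. There is a nonempty set of admissible data, open for the distance $\|u_0-v_0\|_{\infty}+\|\nabla(u_0-v_0)\|_{L^2}$, on which
\[
E(u_0)<kW_1+\ve\qquad\text{and}\qquad T_{\max}(u_0)<\ve .
\]
The solution stays smooth up to time $T_{\max}$ outside the $\ve$-neighbourhoods of the $q_i$. Every weak continuation has a singular point in each of these neighbourhoods before time $\ve$.
\end{theorem}

This covers every closed curve in $\R^n$ and every closed surface other than the sphere. In particular it settles the question of Chen and Lin for $n=2$ on every smooth bounded domain.

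For simply connected $\Sigma$ we need some definitions. A \emph{sweepout} is a continuous family $\alpha_s\in C^\infty(\overline\D;\R^n)$, $s\in\mathbb S^d$, $d\ge0$, whose boundary values are loops in $\Sigma$ with a common base point $p_0=\alpha_s(-1)$ and define a map $\mathbb S^d\to\Omega_{p_0}\Sigma$ which is not null-homotopic. Sweepouts exist because $\Sigma$ is not contractible. Put
\begin{gather*}
W=\inf\{\max_sE(\alpha_s):(\alpha_s)\text{ is a sweepout}\},\\
A(p)=\inf\{E(\omega):\omega\text{ is a free boundary disc},\ p\in\omega(\overline\D)\}\in(0,\infty].
\end{gather*}
Call $p\in\Sigma$ \emph{strictly exposed} if, for some unit vector $\n$ and some $c_0>0$,
\begin{equation}\label{exposed}
\n\cdot(p-X)\ge 2c_0|p-X|^2\qquad\text{for all }X\in\Sigma.
\end{equation}
Such points form a nonempty open subset of $\Sigma$.

\begin{theorem}\label{t:2}
Assume that $A(p)>W/2$ for some strictly exposed point $p$. Given $q\in\partial M$ and $\ve>0$, there is an admissible datum with $E(u_0)<W+\ve$ and $T_{\max}(u_0)<\ve$, whose solution stays smooth up to time $T_{\max}$ outside the $\ve$-neighbourhood of $q$.
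\end{theorem}

\begin{corollary}\label{c:1}
\emph{(a)} If $M$ is compact and $\Sigma$ bounds a Jordan domain $\Omega\subset\R^2$, then the infimum of the energies of the data which blow up in finite time is the area $|\Omega|$.

\emph{(b)} Theorem \ref{t:2} applies to round spheres of dimension at least two, and to closed convex hypersurfaces in $\R^n$, $n\ge3$, whose principal curvatures lie in $[k_-,k_+]$ with $k_+<\sqrt2\,k_-$. It also applies whenever $\dim\Sigma\ge2$ and the free boundary discs of area less than $W$ have only countably many different boundary curves.
\end{corollary}

These results extend the existence of blow-up in \cite{SWZ} to general $M$ and $\Sigma$, and add stability. They do not give the finer information obtained there for the circle, namely the rate and the exact common time and position of the singularities. We also leave open the simply connected $\Sigma$ with $A(p)\le W/2$ at every strictly exposed point.

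The proof uses no explicit bubble, no nondegeneracy and no symmetry. We place a concentrated map on top of the stationary solution $p+y\n$, where $y$ is the normal coordinate at the boundary. This background acts on the bubble as the nonnegative boundary potential $\n\cdot(p-u)$. By a virial identity, the potential forces the bubble to shrink. The main difficulty is that the shrinking bubble radiates and so changes the background which drives it. We control this by an excess decay iteration. It shows that a solution which stays smooth must lose its bubble by a fixed time, and topology forbids this.

That the first-order jet of the background drives the collapse, under a sign condition, is a feature of the constructions in \cite{DDW,SWZ}. Our identity is a relative version, with boundary terms, of the stress-energy identity used by Song and Waldron \cite{SW}, and the sign of its main term is Derrick's scaling argument \cite{Derrick}. Topping used the no-neck property to prove finite time blow-up \cite{Top1}, and the Hopf differential to measure the repulsion between a bubble and a background \cite{Top2}. Deriving blow-up from a topological obstruction is familiar in higher dimensions \cite{CD,CL}. The compactness proof of excess decay follows De Giorgi's scheme.

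\section{Construction of the initial data}

\subsection{Setting up the problem}
Near $q\in\partial M$ we use conformal coordinates $z=(x,y)$ in which $q=0$, $M=\{y\ge0\}$, and the metric is $\kappa(z)(dx^2+dy^2)$ with $\kappa(0)=1$. We write $B_h^+(z_0)=B_h(z_0)\cap\{y\ge0\}$, identify $a\in\R$ with $(a,0)$, and denote integration over $\{y=0\}$ by $\int_\partial$. The flow becomes
\begin{equation}\label{loc}
\kappa u_t=\Delta u,\qquad u\in\Sigma\ \text{ and }\ u_y\perp T_u\Sigma\ \text{ on }\{y=0\}.
\end{equation}
Since $u_t\cdot u_y=0$ on the boundary, for any cut-off function $\chi$ we have
\begin{equation}\label{lei}
\frac d{dt}\int\chi^2|\nabla u|^2+\int\kappa\chi^2|u_t|^2\le C\int|\nabla\chi|^2|\nabla u|^2 .
\end{equation}
The same inequality holds globally on $M$, and the energy is nonincreasing. By the maximum principle, solutions and their weak continuations satisfy $|u|\le\max(\|u_0\|_\infty,\max_\Sigma|X|)$. We will also use Hardy's inequality
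\begin{equation}\label{hardy}
\int_{B_h^+}|f|^2\le C\int_{B_h^+}|z|^2|\nabla f|^2+C\int_{B_h^+\setminus B_{h/2}}|f|^2 .
\end{equation}

Near each point of $\Sigma$ there is a Fermi chart $\Phi=(\Phi',\Phi'')$ of $\R^n$. Here $\Phi'$ gives the coordinates of the nearest point of $\Sigma$, and $\Phi''$ gives the displacement from that point in a normal frame. The boundary conditions in \eqref{loc} are equivalent to
\begin{equation}\label{fermi}
\Phi''(u)=0,\qquad\partial_y\Phi'(u)=0 .
\end{equation}

\subsection{Small energy estimates}
The next two lemmas are standard; compare \cite{CL,Ma}. We include proofs of the versions we need.

\begin{lemma}\label{l:eps}
There is $\ve_0>0$ with the following property. Let $u$ solve \eqref{loc} in $B_{2h}^+(z_0)\times(t_0-h^2,t_0]$, with $\int_{B_{2h}^+(z_0)}|\nabla u|^2\le\ve^2\le\ve_0^2$ at all these times. Then
\begin{equation}\label{eps1}
|\nabla^lu(z,t_0)|\le C_l\,\ve h^{-l}\qquad\text{for }z\in B_h^+(z_0),\ l\ge1 .
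\end{equation}
If $h^2\le t_0$ and the equation and the energy bound hold from time $0$, then $u(z,t_0)$ differs from the mean of $u_0$ over $B_h^+(z_0)$ by at most $C\ve t_0/h^2$.
\end{lemma}

\begin{proof}
Scale to $h=1$. The interior equation is linear, so we work near the boundary. Suppose first that $|\nabla u|\le K$. Testing the equation with cut-off functions shows that $u$ is $\frac12$-H\"older in time. Small boundary cylinders are therefore mapped into Fermi charts. There $v=\Phi(u)$ satisfies
\[
\kappa v_t-\Delta v=-D^2\Phi(u)(\nabla u,\nabla u)=O(K|\nabla v|),
\]
and each component satisfies a homogeneous Dirichlet or Neumann condition. The Poincar\'e inequality and the linear $L^q$ and Schauder estimates give \eqref{eps1}, with constants depending on $K$.

If no uniform bound $K$ held on a smaller cylinder, the usual point selection and rescaling would give a solution with $|\nabla u|\le2$ on a unit backward cylinder and $|\nabla u|=1$ at its vertex. The estimate just proved would give $1\le C\ve_0$, which is false for small $\ve_0$.

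Finally, \eqref{lei} gives $\int_0^{t_0}\int_{B_h^+(z_0)}|u_t|^2\le C\ve^2t_0/h^2$. The mean of $u$ thus moves by at most $C\ve t_0/h^2$, and \eqref{eps1} gives the last assertion.
\end{proof}

Applied to a stationary solution on $\R^2_+$ with $h\to\infty$, the lemma shows that $A(p)\ge\ve_0^2/2$.

\begin{lemma}\label{l:cont}
Let admissible data $u_0^j$ converge in $C^1$ to $u_0$ and agree with it outside a fixed compact set. If the solutions $u^j$ and $u$ exist on $[0,T]$, then $u^j\to u$ uniformly on $M\times[0,T]$.
\end{lemma}

\begin{proof}
By \eqref{lei}, for small $t$ the energy in any ball of radius $t^{1/4}$ is $O(t^{1/2})$ up to time $t$. By Lemma \ref{l:eps},
\begin{equation}\label{short}
|\nabla u^j|\le Ct^{-1/4},\qquad|u^j_t|\le Ct^{-3/4}
\end{equation}
on some interval $(0,t_1]$, uniformly in $j$. The same bounds hold for $u$ on $(0,T]$.

Suppose that \eqref{short} holds on $(0,t']$, and let $w=u^j-u\in L^2$. We have $|Y\cdot(X-X')|\le C|Y||X-X'|^2$ for $X,X'\in\Sigma$ and $Y\perp T_X\Sigma$. With the trace inequality this gives
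\[
\frac12\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2\le Ct^{-1/4}\|w\|^2_{L^2(\partial M)}\le\|\nabla w\|_2^2+Ct^{-1/2}\|w\|_2^2 .
\]
Hence $w\to0$ in $L^2$, uniformly on $[0,t']$. By \eqref{short} and \eqref{eps1}, the convergence is uniform on $M\times[0,t']$, and holds in $C^1$ at time $t'$. Since $\nabla u$ is bounded on $[t_1,T]$, \eqref{lei} and Lemma \ref{l:eps} extend \eqref{short}, for large $j$, over a further interval whose length does not depend on $t'$. Finitely many steps reach $T$.
\end{proof}

\subsection{Choice of the base point}
If $p\in\Sigma$ maximises $|X|$, then $2p\cdot(p-X)\ge|p-X|^2$ on $\Sigma$, so $p$ is strictly exposed. From now on we fix $p$ and $\n$ as in \eqref{exposed}; note that $\n\perp T_p\Sigma$. If $p'\in\Sigma$ is close to $p$ and $\eta\perp T_{p'}\Sigma$ is close to $\n$, then
\begin{equation}\label{pos}
c_0|p'-X|^2\le\eta\cdot(p'-X)\le C|p'-X|^2\qquad\text{for all }X\in\Sigma .
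\end{equation}
For $X$ near $p$ this follows from Taylor's formula and the continuity of the second fundamental form. For the other $X$ it follows from \eqref{exposed} by continuity. In particular the strictly exposed points form an open set.

Let $\Phi$ now be a Fermi chart with $\Phi(p)=0$. Fix $\delta_0>0$ so small that $\Phi$ is defined on $B_{2\delta_0}(p)$ and $\mathcal B=\Sigma\cap B_{\delta_0}(p)$ deformation retracts to $p$. A path in $\Sigma$ with end points in $\mathcal B$ is \emph{essential} if closing it up inside $\mathcal B$ gives a noncontractible loop.

\subsection{The final ansatz}\label{s:ansatz}
Let $(\alpha_s)$ be a sweepout, or a single map with noncontractible boundary loop, and let $p_0=\alpha_s(-1)$. Let $\chi_0$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Transfer $\alpha_s$ conformally to $\R^2_+$, sending $-1$ to $\infty$, and put $\zeta=-1/z$. We make three changes.
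\begin{itemize}
\item Compose with $\zeta\mapsto(1-\chi_0(|\zeta|/h))\zeta$. This makes $\alpha_s=p_0$ for $|\zeta|\le h$, at an energy cost $O(h^2)$.
\item For $|\zeta|\le h$, replace $p_0$ by $\Gamma(h'\log(h/|\zeta|))$, where $\Gamma:[0,\infty)\to\Sigma$ is smooth, equals $p_0$ near $0$, and equals $p$ on $[1,\infty)$. The cost is $O(h')$.
\item Compose with $(x,y)\mapsto(x,(1-\chi_0(y/h''))y)$. The cost is $O(h'')$.
\end{itemize}
After a dilation we obtain a continuous family of smooth maps $\hat\alpha_s$, equal to $p$ outside $B_1^+$, with $\hat\alpha_s\in\Sigma$ and $\partial_y\hat\alpha_s=0$ on $\{y=0\}$. Their energies exceed those of the $\alpha_s$ by as little as we wish. The boundary loops, now based at $p$, are still homotopically nontrivial.

For $0<2\mu<R$, with $R$ small, set
\begin{equation}\label{ansatz}
u_0^s(z)=\hat\alpha_s(z/\mu)+\big(\chi_0(|z|/R)-\chi_0(|z|/\mu)\big)\,y\,\n
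\end{equation}
in the chart, and $u_0^s=p$ elsewhere. These data are admissible. The map $U_0=u_0^s-p-y\n$ vanishes on $B_R^+\setminus B_{2\mu}$, and
\begin{equation}\label{ansatz2}
E(u_0^s)\le E(\hat\alpha_s)+CR^2,\qquad\int_{B_R^+}\big(|z|^2|\nabla U_0|^2+|U_0|^2\big)\le C\mu^2 .
\end{equation}

\section{The virial identity and the iteration scheme}

A \emph{frame} is a triple $F=(p',\xi,\eta)$ with $p'\in\Sigma$, $\xi\in T_{p'}\Sigma$ and $\eta\perp T_{p'}\Sigma$. Put $F_0=(p,0,\n)$. To a frame and a point $a\in\R$ we associate the affine map $L(z)=p'+(x-a)\xi+y\eta$.

\begin{lemma}\label{l:virial}
Let $u$ solve \eqref{loc}, and put
\[
U=u-L,\qquad V=\eta\cdot(p'-u),\qquad S_{il}=\partial_iU\cdot\partial_lU-\tfrac12|\nabla U|^2\delta_{il}.
\]
Let $\phi(z)$ be smooth and compactly supported, with $\phi_y=0$ on $\{y=0\}$. Then, for every constant $\gamma$, the function $J=\frac12\int\phi|\nabla U|^2+\int_\partial\phi V$ satisfies
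\begin{equation}\label{virial}
\begin{aligned}
J'+\int\kappa\phi|u_t|^2+\gamma\int_\partial\phi_{xx}V
={}&\gamma\int\nabla^2\phi:S-\gamma\int_\partial\phi_x\,\xi\cdot u_y\\
&+\int(\gamma\kappa-1)(\nabla\phi\cdot\nabla U)\cdot u_t .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
On $\{y=0\}$ we have $u_t\cdot u_y=u_x\cdot u_y=0$. Also $\xi\cdot\eta=0$. Therefore
\[
U_y\cdot u_t=V_t,\qquad S_{12}=V_x-\xi\cdot u_y\qquad\text{on }\{y=0\}.
\]
Since $\Delta U=\kappa u_t$, the first relation gives
\[
J'=-\int\kappa\phi|u_t|^2-\int(\nabla\phi\cdot\nabla U)\cdot u_t .
\]
The second relation and the identity $\partial_lS_{il}=\partial_iU\cdot\Delta U$ give
\[
\int(\nabla\phi\cdot\nabla U)\cdot\Delta U=-\int\nabla^2\phi:S+\int_\partial\phi_{xx}V+\int_\partial\phi_x\,\xi\cdot u_y .
\]
Now write $u_t=\gamma\Delta U-(\gamma\kappa-1)u_t$ in the last term of $J'$.
\end{proof}

The tensor $S$ is trace-free, so $\nabla^2\phi:S=0$ wherever $\phi=|z-a|^2$, however large the energy density is. This weight also makes a concentrated bubble almost invisible. We therefore define the \emph{excess} on the cylinder $Q=B_r^+(a)\times[T-r^2,T]$ by
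\begin{align*}
\mathcal E(a,r,F)={}&\sup_{T-r^2\le t\le T}\int_{B_r^+(a)}\big(|z-a|^2|\nabla U|^2+|U|^2\big)\\
&+\iint_Q|z-a|^2|u_t|^2+\int_{T-r^2}^T\int_{a-r}^{a+r}|u(x,0,t)-p'|^2\,dx\,dt .
\end{align*}
Fix $\sigma\in(0,\frac12)$ and finite constants $\Lambda,\Lambda_0$. For a solution $u$ of \eqref{loc} in $Q$ we consider three hypotheses.
\begin{enumerate}
\item[(H1)] $|u|\le\Lambda_0$, $\iint_Q|u_t|^2\le\Lambda_0$, and $E(u(t);B_r^+(a))\le\Lambda$ for all $t$.
\item[(H2)] Either $\Lambda<2A(p)$; or $\Lambda<W_1+A(p)$ and the path $u(\cdot,0,t)$ on $[a-\frac r2,a+\frac r2]$ is essential for all $t\in[T-\frac34r^2,T]$.
\item[(H3)] $\mathcal E(a,r,F)\le r^{4+2\sigma}$.
\end{enumerate}

\begin{lemma}\label{l:point}
Assume \emph{(H1)} and \emph{(H3)}, with $r$ small and $|F-F_0|\le1$. Then
\[
|u(z,t)-p'|\le C\Big(\frac{r^{2+\sigma}}{|z-a|}+r\Big)\qquad\text{for }|z-a|\le\tfrac34r,\quad T-\tfrac34r^2\le t\le T .
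\]
\end{lemma}

\begin{proof}
Let $h=|z-a|$. At every time, (H3) gives
\[
\int_{B_{h/4}^+(z)}\big(|\nabla u|^2+h^{-2}|u-p'|^2\big)\le C(r^{4+2\sigma}h^{-2}+r^2).
\]
If $h\ge C_1r^{2+\sigma}$ with $C_1$ large, apply Lemma \ref{l:eps}. Otherwise use $|u|\le\Lambda_0$.
\end{proof}

The core of the paper is the following statement, proved in Section \ref{s:decay}.

\begin{prop}\label{p:decay}
There are $\theta\in(0,\frac1{20})$ and $\ve_1>0$ with the following property. Assume \emph{(H1)--(H3)} and $r+|a|+|F-F_0|\le\ve_1$. Then there are $a'\in\R$ and a frame $F'$ such that
\[
|a'-a|\le r^2,\qquad|F'-F|\le r^{\sigma/2},\qquad\mathcal E(a',\theta r,F')\le(\theta r)^{4+2\sigma}.
\]
\end{prop}

The changes of frame are summable over the scales $\theta^ir$. The background thus stays close to $F_0$, and the potential keeps the sign \eqref{pos} at all scales.

\section{Decay theory for the inner region}\label{s:decay}

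\subsection{A weighted estimate}

\begin{lemma}\label{l:weight}
Given $\beta\in(0,2)$ and $C_0>0$, there are $\delta_*,C>0$ with the following property. Let $0<\ell<0.1$, let $\mathcal A=\{\ell<|z|<0.7\}\subset\R^2$, and let $v\in W^{2,2}(\mathcal A)$ satisfy $|v|\le\delta_*$ and $|\Delta v|\le C_0(|\nabla v|^2+f)$. Then
\begin{align*}
\int_{2\ell<|z|<0.6}|z|^\beta|\nabla v|^2\le{}&C\int_{\mathcal A}|z|^{\beta+2}f^2+C\ell^\beta\Big(1+\int_{\mathcal A}|\nabla v|^2\Big)\\
&+C\int_{0.6<|z|<0.7}\big(|v|^2+|\nabla v|^2\big).
\end{align*}
\end{lemma}

\begin{proof}
Write $z=e^{s+i\vartheta}$. In this proof the operators $\nabla,\Delta$ and the integrals refer to the flat cylinder $(s,\vartheta)$. For compactly supported $g$,
\begin{equation}\label{fourier}
\int e^{\beta s}\big(|g|^2+|\nabla g|^2+|\nabla^2g|^2\big)\le C\int e^{\beta s}|\Delta g|^2 .
\end{equation}
Indeed, $e^{\beta s/2}\Delta e^{-\beta s/2}$ has symbol $(ik-\frac\beta2-l)(ik-\frac\beta2+l)$, where $k\in\R$ and $l\in\mathbb Z$. Its modulus is at least $c(1+k^2+l^2)$, because $\beta/2\notin\mathbb Z$.

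Let $\chi(s)$ be a cut-off function supported in $\mathcal A$, equal to $1$ for $2\ell\le|z|\le0.6$, with derivatives bounded independently of $\ell$. Put
\begin{gather*}
I_1=\int e^{\beta s}\chi^4\big(|\nabla v|^2+|\nabla^2v|^2\big),\qquad I_2=\int e^{\beta s}\chi^4|\nabla v|^4,\\
I_3=\int_{\{0<\chi<1\}}e^{\beta s}\big(|v|^2+|\nabla v|^2\big).
\end{gather*}
Applying \eqref{fourier} to $\chi^2v$ gives $I_1\le CI_2+CI_3+C\int_{\mathcal A}e^{(\beta+4)s}f^2$. Integrating by parts,
\[
I_2=-\int v\cdot\operatorname{div}\big(e^{\beta s}\chi^4|\nabla v|^2\nabla v\big)\le C\delta_*I_2^{1/2}(I_1+I_3)^{1/2}.
\]
So $I_2\le C\delta_*^2(I_1+I_3)$, and for small $\delta_*$ this term can be absorbed. Returning to the variable $z$ proves the lemma.
\end{proof}

\subsection{Rescaling and localisation of the bubble}
We prove Proposition \ref{p:decay} by contradiction. Fix $\theta<\frac1{20}$ with $C_*\theta^6<\theta^{4+2\sigma}$, where $C_*$ is the absolute constant in Step 4 below. Suppose that the conclusion fails for a sequence of solutions $u_j$ satisfying (H1)--(H3), with
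\[
r_j\to0,\qquad a_j\to0,\qquad F_j=(p_j,\xi_j,\eta_j)\to F_0 .
\]
Replace $u_j$ by $u_j(a_j+r_jz,T_j+r_j^2t)$. We usually omit the index $j$. Constants may depend on the sequence, but not on $j$.

Now $u$ solves \eqref{loc} in $B_1^+\times(-1,0]$, with $\kappa\to1$ smoothly and $|\nabla\kappa|\le Cr$. Put
\begin{gather*}
m=r^{1+\sigma},\qquad L=p_j+r(x\xi+y\eta),\qquad U=u-L,\\
D(t)=\int_{B_1^+}(|z|^2+m^2)|u_t|^2,\qquad P(t)=\int_{-3/4}^{3/4}|u(x,0,t)-p_j|^2dx .
\end{gather*}
Note that $r^2=o(m)$ and $r^3=o(m^2)$. Hypotheses (H1) and (H3) give
\begin{equation}\label{bounds}
\sup_t\int_{B_1^+}\big(|z|^2|\nabla U|^2+|U|^2\big)\le m^2,\qquad\int_{-1}^0(D+rP)\,dt\le Cm^2 .
\end{equation}
In particular $\int_{B_1^+}|u-p_j|^2\le Cr^2$. By Lemma \ref{l:point},
\begin{equation}\label{point}
|u-p_j|\le C\Big(\frac m{|z|}+r\Big)\qquad\text{in }B_{3/4}^+\times[-\tfrac34,0].
\end{equation}
Together with $|u|\le\Lambda_0$, this gives $P(t)\le Cm$ for $t\ge-\frac34$.

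Call $t\in[-\frac34,0]$ \emph{good} if $D(t)\le m$, and \emph{bad} otherwise. The bad times have measure at most $Cm$. The next lemma is the only place where (H2) is used.

\begin{lemma}\label{l:cluster}
For each $\delta\in(0,\delta_0)$ there is $K$ with the following property. For large $j$ and every good $t$, there is $b=b(t)\in\R$ with $|b|\le Km$ such that
\[
|u(\cdot,t)-p|<\delta\quad\text{in }B_{3/4}^+\setminus B_\ell(b),\qquad\text{where }\ \ell=\ell(t)=K(P(t)+m^2).
\]
\end{lemma}

\begin{proof}
By \eqref{point}, the set $Z=\{z\in B_{3/4}^+:|u(z,t)-p|\ge\delta\}$ lies in $B_{Cm}$. If $Z$ is empty, take $b=0$. Otherwise let $\overline{B_h(b)}$ be the smallest closed disc with real centre which contains $Z$. Then $h+|b|\le Cm$.

If the lemma fails, there are good times $t_j$, along a subsequence, at which $h_j/(P+m^2)\to\infty$. The maps $v_j(z)=u(b_j+h_jz,t_j)$ satisfy
\[
\|\Delta v_j\|_{L^2}\le Ch_jm^{-1/2}\to0,\qquad\int_\partial|v_j-p_j|^2\le P/h_j\to0 .
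\]
Any weak limit is bounded and harmonic in $\R^2_+$ with boundary value $p$, and so equals $p$. By Proposition \ref{p:JLZ}(i), we may assume that off a finite set $S\subset\R$ the $v_j$ are locally bounded in $W^{2,2}$ and converge to $p$, locally uniformly and in $H^1_{\rm loc}$. We may also assume that the closures of the rescaled sets $Z$ converge in the Hausdorff sense. Their limit $S'$ is contained in $S$. By the minimality of $h_j$, the set $S'$ has at least two points.

Let $x_i\in S'$. Take a radial cut-off function $\chi$, equal to $1$ near $x_i$ and supported in a small disc $G_i$ around $x_i$. We choose the $G_i$ disjoint, with $\overline{G_i}\cap S=\{x_i\}$. Define
\[
v_j^i=\begin{cases}v_j&\text{where }\chi=1,\\ \Phi^{-1}(\chi\Phi(v_j))&\text{where }0<\chi<1,\\ p&\text{where }\chi=0.\end{cases}
\]
By \eqref{fermi} this map satisfies the boundary conditions. Its Laplacian is bounded in $L^2$, and $E(v_j^i)=E(v_j;G_i)+o(1)$. It converges weakly to $p$, but not uniformly. Transfer it conformally to $\D$ and apply Proposition \ref{p:JLZ}. There is at least one disc $\omega_l$, and by connectedness one of these discs passes through $p$. Hence
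\[
\liminf_jE(v_j;G_i)\ge A(p)\qquad\text{for every }x_i\in S'.
\]
Thus $\Lambda\ge2A(p)$, which excludes the first alternative in (H2).

In the second alternative the boundary path of $v_j$ is essential, and it lies in $\mathcal B$ outside small intervals around the points of $S'$. So one of the maps $v_j^i$ has a noncontractible boundary loop, and hence energy at least $W_1$. This gives $\Lambda\ge W_1+A(p)$, again a contradiction.
\end{proof}

Put
\[
\beta=\frac{2+2\sigma}{1+2\sigma}\in(1,2).
\]

\begin{lemma}\label{l:neck}
If $\delta$ in Lemma \ref{l:cluster} is fixed small enough, then at good times
\[
\int_{B_{1/2}^+}|z-b|^{\beta'}|\nabla U|^2\le C(\ell^{\beta'}+D+m^2)\qquad\text{for }\beta'\in\{1,\beta\}.
\]
\end{lemma}

\begin{proof}
In $B_{3/4}^+\setminus B_\ell(b)$ let $v=\Phi(u)-\Phi(p_j)-D\Phi(p_j)(L-p_j)$. By \eqref{fermi}, $v''=0$ and $v'_y=0$ on $\{y=0\}$. Reflecting $v'$ evenly and $v''$ oddly gives a $W^{2,2}$ map on a full annulus centred at $b$. With constants independent of $\delta$,
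\begin{gather*}
|v|\le C\delta,\qquad|\Delta v|\le C(|\nabla v|^2+|u_t|+r^2),\\
|v|\le C(|U|+|u-p_j|^2),\qquad|\nabla v-D\Phi(u)\nabla U|\le Cr|u-p_j| .
\end{gather*}
By \eqref{bounds} and \eqref{point}, the $H^1$ norm of $v$ on $\{0.6<|z-b|<0.7\}$ is at most $Cm$. Also $\ell\le Cm$ and $|z-b|^{\beta'+2}\le C(|z|^2+m^2)$. Lemma \ref{l:weight} therefore gives the asserted bound for $\nabla v$ on $\{2\ell<|z-b|<0.6\}$. Replacing $\nabla v$ by $\nabla U$ costs at most $Cr^4\le Cm^2$. The half-disc $B_{2\ell}^+(b)$ contributes at most $C\ell^{\beta'}$, by (H1).
\end{proof}

\subsection{Estimate of the tangential term}
We next show that the term containing $\xi$ in \eqref{virial} is negligible.

\begin{lemma}\label{l:cross}
Let $\zeta=\zeta_j(z)$ be uniformly Lipschitz functions, supported in $B_{1/2}$, with $|\zeta(0)|\le Cm$. Then
\[
r\int_{-3/4}^0\Big|\int_\partial\zeta\,\xi\cdot u_y\Big|\,dt=o(m^2).
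\]
\end{lemma}

\begin{proof}
At bad times put $b(t)=0$. Fix a cut-off function $\chi$ supported in $B_{1/2}$ and equal to $1$ near $0$. Write $\zeta=\zeta(b)\chi+\zeta_1$, so that $|\zeta(b)|\le Cm$ and $|\zeta_1|\le C|z-b|$.

Since $\xi\cdot u_y=\xi\cdot U_y$, the divergence theorem gives
\[
\Big|\int_\partial\chi\,\xi\cdot u_y\Big|\le C\int\big(\chi|u_t|+|\nabla\chi||\nabla U|\big)\le C\big(D^{1/2}|\log m|^{1/2}+m\big).
\]
So the contribution of $\zeta(b)\chi$ is at most $Crm^2|\log m|^{1/2}=o(m^2)$.

Let $\Pi(X)$ be the orthogonal projection onto $T_X\Sigma$, extended to a smooth compactly supported function of $X\in\R^n$. Put $Y(X)=\xi-\Pi(X)\xi$. Then $Y(p_j)=0$ and $|DY|\le C|\xi|$. On the boundary, $\xi\cdot u_y=Y(u)\cdot u_y$. By the divergence theorem,
\begin{align*}
\Big|\int_\partial\zeta_1\,\xi\cdot u_y\Big|&\le C|\xi|\int_{B_{1/2}^+}\Big(|z-b||\nabla u|^2+|u-p_j||\nabla u|+|z-b||u-p_j||u_t|\Big)\\
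&\le C|\xi|\Big(\int_{B_{1/2}^+}|z-b||\nabla U|^2+D+r^2\Big).
\end{align*}
For the middle term we used the Hardy inequality
\[
\int_{B_{1/2}^+}\frac{|f|^2}{|z-b|}\le C\int_{B_{1/2}^+}\big(|z-b||\nabla f|^2+|f|^2\big)\qquad\text{with }f=u-p_j .
\]
At good times, Lemma \ref{l:neck} gives $\int_{B_{1/2}^+}|z-b||\nabla U|^2\le C(P+D+m^2)$. At bad times this integral is at most $m\|\nabla U\|_{L^2}\le Cm$, and the bad times have measure at most $Cm$. By \eqref{bounds}, the contribution of $\zeta_1$ is therefore at most $C|\xi|(m^2+rm^2+r^3)$. This is $o(m^2)$, because $\xi\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:decay}}\mbox{}

\textbf{Step 1.} \emph{The linear limit.} By \eqref{bounds} and Lemma \ref{l:eps}, the map $u-p_j$ and all its derivatives are $O(r)$ on compact subsets of $(B_1^+\setminus\{0\})\times(-1,0]$. On the boundary, away from $0$, the quantities
\[
(I-\Pi(p_j))U=(I-\Pi(p_j))(u-p_j),\qquad\Pi(p_j)U_y=(\Pi(p_j)-\Pi(u))u_y
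\]
and their tangential and time derivatives are thus $O(r^2)=o(m)$. By the linear estimates for the Dirichlet and Neumann problems, a subsequence of $U/m$ converges smoothly on these compact sets to a solution $w$ of the heat equation.

The part of $w$ tangent to $T_p\Sigma$ satisfies the Neumann condition, and the normal part satisfies the Dirichlet condition. Reflect them evenly and oddly, respectively. Then $w$ solves the heat equation in $(B_1\setminus\{0\})\times(-1,0]$, and $\sup_t\int_{B_1}|w|^2\le2$.

For a function $f$, let $f^\sharp$ denote $f$ minus its mean over circles centred at $0$. We claim that $w^\sharp$ solves the heat equation across $z=0$. It suffices to test with functions $\varphi^\sharp$, where $\varphi$ is a test function, and these satisfy $|\varphi^\sharp|\le C|z|$. Cutting off $\varphi^\sharp$ in $B_h$ produces an error at most
\[
\frac Ch\iint_{|z|<h}|w^\sharp|\le C\Big(\iint_{|z|<h}|w|^2\Big)^{1/2},
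\]
which tends to $0$ with $h$. Hence $w^\sharp$ is smooth, and the angular derivative satisfies
\begin{equation}\label{ang}
|w_\vartheta|\le C|z|\qquad\text{in }B_{1/2}\times[-\tfrac34,0].
\end{equation}

\textbf{Step 2.} \emph{No excess concentrates on the axis.} By \eqref{bounds} there is $t_j\in[-\frac34,-\frac12]$ with $D(t_j)+rP(t_j)\le Cm^2$. This time is good, and $\ell(t_j)\le Cm^2/r=Cr^{1+2\sigma}$. By the choice of $\beta$, we have $\ell(t_j)^\beta\le Cm^2$. Put $c=b(t_j)$, and let $(\rho,\vartheta)$ be polar coordinates centred at $c$. Lemma \ref{l:neck} gives
\begin{equation}\label{start}
\int_{B_{1/2}^+}\rho^\beta|\nabla U(t_j)|^2\le Cm^2 .
\end{equation}

Let $\psi$ be smooth, with $\psi(s)=s$ on $[0,1]$, $\psi''<0$ on $(1,4)$, and $\psi$ constant on $[4,\infty)$. We take $\chi_0\ge0$. For $0<\ve<\theta$ set
\[
\phi=\ve^2\psi(\rho^2/\ve^2)\,\chi_0(8\rho).
\]
Apply Lemma \ref{l:virial} with this weight, the frame $(p_j,r\xi,r\eta)$, and $\gamma=1/\kappa(c)$. Integrate from $t_j$ to any $t\in[-\frac12,0]$. Below, $C$ does not depend on $\ve$, and $o(m^2)$ refers to $j\to\infty$ with $\ve$ fixed. The terms are estimated as follows.
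\begin{itemize}
\item We have $\phi\le C\min(\rho^2,\ve^2)\le C\ve^{2-\beta}\rho^\beta$. So \eqref{start}, \eqref{pos} and $rP(t_j)\le Cm^2$ give $J(t_j)\le C\ve^{2-\beta}m^2$.
\item By \eqref{pos}, $V\ge c_0r|u-p_j|^2\ge0$ on the boundary. For $\rho\le\ve$ we have $\phi_{xx}=2$. For $\rho\ge\ve$, \eqref{pos} and \eqref{point} give $V=O(r^3)=o(m^2)$.
\item The term containing $\xi$ is $o(m^2)$, by Lemma \ref{l:cross} with $\zeta=\phi_x$.
\item We have $|\gamma\kappa-1||\nabla\phi|\le Cr\rho^2$. So the last term of \eqref{virial} is at most $CrmD^{1/2}$, and its time integral is $o(m^2)$.
\item For $\rho\le\frac18$,
\[
\nabla^2\phi:S=2\frac{\rho^2}{\ve^2}\,\psi''\Big(\frac{\rho^2}{\ve^2}\Big)\Big(|U_\rho|^2-\frac{|U_\vartheta|^2}{\rho^2}\Big).
\]
This is supported in $\ve\le\rho\le2\ve$, and its radial part is nonpositive. By Step 1 and \eqref{ang}, its angular part contributes at most $C\ve^2m^2+o(m^2)$. The region $\rho\ge\frac18$ contributes at most $C\ve^2m^2$, by \eqref{bounds}.
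\end{itemize}
Collecting these estimates, we obtain
\begin{equation}\label{nodefect}
\begin{aligned}
&\sup_{-1/2\le t\le0}\int_{B_\ve^+(c)}\rho^2|\nabla U|^2+\int_{-1/2}^0\Big(\int_{B_\ve^+(c)}\rho^2|u_t|^2+r\int_{c-\ve}^{c+\ve}|u-p_j|^2dx\Big)dt\\
&\qquad+\int_{-1/2}^0\int_{\frac54\ve<\rho<\frac74\ve}|U_\rho|^2\ \le\ C\ve^{2-\beta}m^2+o(m^2).
\end{aligned}
\end{equation}

\textbf{Step 3.} \emph{The limit is smooth.} Since $c\to0$, the last term of \eqref{nodefect} gives
\[
\int_{-1/2}^0\int_{\frac54\ve<|z|<\frac74\ve}|w_\rho|^2\le C\ve^{2-\beta}.
\]
Let $\chi_\ve$ be a radial function which rises from $0$ to $1$ in this annulus, with $\|\nabla\chi_\ve\|_{L^2}\le C$. For $\varphi\in C_c^\infty(B_1\times(-\frac12,0))$,
\[
\iint w\,\chi_\ve(\varphi_t+\Delta\varphi)=\iint\big(\varphi\,\nabla\chi_\ve\cdot\nabla w-w\,\nabla\chi_\ve\cdot\nabla\varphi\big)\to0\qquad\text{as }\ve\to0 .
\]
So $w$ is a smooth solution of the heat equation in $B_1\times(-\frac12,0]$.

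\textbf{Step 4.} \emph{The new frame.} Evaluate $w,w_x,w_y$ at $(z,t)=(0,0)$, and call the values $e_0,e_1,e_2$. Put $w_1=e_0+xe_1+ye_2$. By symmetry, $e_0,e_1\in T_p\Sigma$ and $e_2\perp T_p\Sigma$. The $L^2$ bound on $w$ gives, with an absolute constant $C$,
\begin{equation}\label{taylor}
|w-w_1|\le C\theta^2,\quad|\nabla(w-w_1)|\le C\theta,\quad|w_t|\le C\qquad\text{in }B_{2\theta}\times[-\theta^2,0].
\end{equation}
Let $p_j'$ be the point of $\Sigma$ nearest to $p_j+me_0$, and put
\[
\xi'=\Pi(p_j')\Big(\xi+\frac mre_1\Big),\qquad\eta'=(I-\Pi(p_j'))\Big(\eta+\frac mre_2\Big).
\]
Then $F'=(p_j',\xi',\eta')$ is a frame, and $|F'-F_j|\le Cr^\sigma$. The point $a'=a_j+rc$ satisfies $|a'-a_j|\le Cr^{2+\sigma}$. Since $|c|+|p_j'-p_j|\le Cm$, the corresponding rescaled affine map satisfies
\[
L':=p_j'+r((x-c)\xi'+y\eta')=L+mw_1+o(m)\qquad\text{in }C^1(B_1^+).
\]

By scaling, $r^{-2}\mathcal E(a',\theta r,F')$ equals
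\begin{align*}
&\sup_{-\theta^2\le t\le0}\int_{B_\theta^+(c)}\big(\rho^2|\nabla(u-L')|^2+|u-L'|^2\big)\\
&\qquad+\int_{-\theta^2}^0\Big(\int_{B_\theta^+(c)}\rho^2|u_t|^2+r\int_{c-\theta}^{c+\theta}|u-p_j'|^2dx\Big)dt .
\end{align*}
In the region $\rho\ge\ve$ the boundary term is $O(r^3)$. By Step 1 and \eqref{taylor}, this region contributes at most $C_*\theta^6m^2+o(m^2)$, with $C_*$ absolute. The region $\rho\le\ve$ contributes at most $C\ve^{2-\beta}m^2+o(m^2)$. This follows from \eqref{nodefect}, together with \eqref{hardy} and the boundedness of $w$ for the term $|u-L'|^2$. Letting $j\to\infty$ and then $\ve\to0$, we find
\[
\limsup_j\frac{\mathcal E(a',\theta r,F')}{r^{4+2\sigma}}\le C_*\theta^6<\theta^{4+2\sigma}.
\]
So the conclusion of Proposition \ref{p:decay} holds for large $j$. This contradiction completes the proof.\qed

\section{Closing the iteration and proof of the main results}

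We first show that a solution which stays smooth must lose its bubble. Let $\mathcal P_u(t)$ denote the path $x\mapsto u(x,0,t)$, $|x|\le r/2$.

\begin{prop}\label{p:ext}
Fix a chart $B_R^+$, a number $\tau\in(0,1)$ and finite constants $\Lambda_0,\Lambda_1$. Let $\lambda>0$ be sufficiently small, and put $r=\lambda^{\tau/2}$. Let $u$ be a solution of \eqref{loc} in $B_R^+\times[0,r^2]$, with $|u|\le\Lambda_0$ and $E(u(t);B_R^+)\le\Lambda_0$. Put $U_0=u_0-p-y\n$, and suppose that
\begin{equation}\label{crit}
\begin{gathered}
E(u_0;B_R^+)<\Lambda_1,\qquad\int_{B_R^+}\big(|z|^2|\nabla U_0|^2+|U_0|^2\big)<\lambda^2,\\
\sup_{B_r^+\setminus B_{r/4}}|u_0-p|<\frac{\delta_0}2 .
\end{gathered}
\end{equation}
Assume either that $\Lambda_1<2A(p)$, or that $\Lambda_1<W_1+A(p)$ and $\mathcal P_u(0)$ is essential. Then the end points of $\mathcal P_u(t)$ lie in $\mathcal B$ for all $t\in[0,r^2]$, and the whole path $\mathcal P_u(r^2)$ lies in $\mathcal B$.
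\end{prop}

\begin{proof}
Choose $\sigma\in(0,\frac12)$ with $\tau(2+\sigma)<2$. Choose $\Lambda>\Lambda_1$ satisfying the same strict inequality as $\Lambda_1$. Put $T=r^2$.

\textbf{Step 1.} \emph{The first scale.} By \eqref{lei}, hypothesis (H1) holds with $a=0$ for small $r$, after enlarging $\Lambda_0$. To verify (H3), apply Lemma \ref{l:virial} with $F=F_0$, $\gamma=1$ and
\[
\phi=\chi^2\,\frac{|z|^2}{(1+|z|^2/r^2)^2},
\]
where $\chi$ is a radial cut-off function supported in $B_R$ and equal to $1$ on $B_{R/2}$. A direct computation gives
\[
\nabla^2\phi=\frac{2\chi^2}{(1+|z|^2/r^2)^2}\,I+O(r^{-2}\phi+r^4),\qquad|z|^2|\nabla\phi|^2\le C\phi(\phi+r^4).
\]
Here $\xi=0$ and $|\kappa-1|\le C|z|$. Using \eqref{pos} and the Cauchy--Schwarz inequality in \eqref{virial}, we get
\[
J'+\frac12\int\kappa\phi|u_t|^2+\frac{c_0}2\int_{-r}^r|u-p|^2dx\le Cr^{-2}J+Cr^4 .
\]
At $t=0$ we have $V\le C|U_0|^2$ on the boundary. Integrating $\partial_y(x^2\chi^2|U_0|^2)$ and using \eqref{crit} gives $J(0)\le C\lambda^2$.

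Note that $\phi\ge|z|^2/4$ on $B_r^+$. By Gronwall's inequality, every term of $\mathcal E(0,r,F_0)$ except $\int|U|^2$ is at most $C(\lambda^2+r^6)$. On $B_r^+\setminus B_{r/2}$, the same bound for $\int|U|^2$ follows by integrating $u_t$ in time. It extends to $B_r^+$ by \eqref{hardy}. Thus, for small $\lambda$,
\[
\mathcal E(0,r,F_0)\le C(r^{4/\tau}+r^6)\le r^{4+2\sigma}.
\]

In particular, the energy in $B_r^+\setminus B_{r/4}$ is $O(r^2)$ at all times. Apply the last assertion of Lemma \ref{l:eps} at $z_0=\pm r/2$, with $t_0=t$ and $h=\sqrt t/8$. It gives
\[
|u(\pm\tfrac r2,0,t)-p|\le\tfrac12\delta_0+Cr<\delta_0\qquad\text{for }0<t\le T.
\]
This proves the claim about the end points. In the second alternative $\mathcal P_u(t)$ therefore stays essential, so (H2) holds in both cases.

\textbf{Step 2.} \emph{The iteration.} Put $r_i=\theta^ir$ and $a_0=0$. We construct $a_i$ and $F_i$ such that (H1)--(H3) hold for $(a_i,r_i,F_i)$, with
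\[
|a_{i+1}-a_i|\le r_i^2,\qquad|F_{i+1}-F_i|\le r_i^{\sigma/2}.
\]
Suppose this has been done up to the index $i$. Then $r_i+|a_i|+|F_i-F_0|\le Cr^{\sigma/2}\le\ve_1$. So Proposition \ref{p:decay} provides $a_{i+1}$ and $F_{i+1}$ satisfying (H3). For small $r$,
\begin{equation}\label{nest}
B_{r_i^{3/2}}(a_i)\subset B_{r_{i+1}/2}(a_{i+1})\subset B_{r_{i+1}}(a_{i+1})\subset B_{r_i/2}(a_i).
\end{equation}
Hence (H1) is inherited. By Lemma \ref{l:point},
\begin{equation}\label{annuli}
|u(z,t)-p|\le Cr^{\sigma/2}<\delta_0\qquad\text{if }r_i^{3/2}\le|z-a_i|\le\tfrac12r_i,\quad t\ge T-\tfrac34r_i^2 .
\end{equation}
An essential path thus stays essential when it is restricted to the next interval. So (H2) is inherited too, and the induction continues.

By \eqref{nest}, the annuli in \eqref{annuli} cover the closed half-disc of radius $r/2$, except for the point $\lim a_i$. Since $u(\cdot,T)$ is continuous, \eqref{annuli} holds on the whole half-disc at time $T$.
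\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Fix a strictly exposed point $p$, a number $\tau\in(0,1)$, and $\Lambda_1$ with
\[
W_1<\Lambda_1<W_1+\min(A(p),\ve/k).
\]
By Section \ref{s:ansatz} there is a map $\hat\alpha$ with noncontractible boundary loop and $E(\hat\alpha)<\Lambda_1$. Define $u_0$ by \eqref{ansatz} in disjoint charts around the points $q_i$, and by $p$ elsewhere. Take $R$ so small that each chart carries energy less than $\Lambda_1$, and that $u_0=p$ outside the $\ve/2$-neighbourhoods of the $q_i$. The bounds for $\|u_0\|_\infty$ and $E(u_0)$ do not depend on $\mu$, and they determine $\Lambda_0$.

Let $\mu$ be a small fixed multiple of $\lambda$, and let $\lambda$ be small. By \eqref{ansatz2}, in every chart \eqref{crit} holds and $\mathcal P_u(0)$ is essential. These conditions, and the inequality $E(u_0)<kW_1+\ve$, persist in a neighbourhood of $u_0$.

Take a datum in this neighbourhood. Suppose that the solution, or a weak continuation of it, is smooth in $B_R^+\times(0,r^2]$ for one of the charts. By Proposition \ref{p:ext}, the essential path $\mathcal P_u(0)$ is deformed into $\mathcal B$ while its end points stay in $\mathcal B$. This is impossible. Hence $T_{\max}\le r^2=\lambda^\tau<\ve$, and every weak continuation has a singular point in each chart by time $\lambda^\tau$.

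Finally, if the neighbourhood and $\lambda$ are small, \eqref{lei} keeps the energy outside the $3\ve/4$-neighbourhoods of the $q_i$ below $\ve_0^2/2$ until time $T_{\max}$. Lemma \ref{l:eps} then gives the asserted smoothness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
Choose $\Lambda_1$ with $W<\Lambda_1<\min(2A(p),W+\ve)$. By Section \ref{s:ansatz} there is a family $(\hat\alpha_s)$ whose boundary loops are not null-homotopic in $\Omega_p\Sigma$, and with $\max_sE(\hat\alpha_s)<\Lambda_1$. Choose $R$, $\lambda$ and $\mu$ as above. The data \eqref{ansatz} then satisfy \eqref{crit} for all $s$.

Suppose that all the solutions $u^s$ exist on $[0,r^2]$. By Lemma \ref{l:cont}, the paths $\mathcal P_{u^s}(t)$ depend continuously on $(s,t)$. By Proposition \ref{p:ext}, their end points stay in $\mathcal B$, and at time $r^2$ they lie entirely in $\mathcal B$. Join the end points to $p$ by the retraction of $\mathcal B$. We obtain a homotopy in $\Omega_p\Sigma$ from the boundary loops of the $\hat\alpha_s$, up to reparametrisation, to a family of loops in $\mathcal B$. The latter family is null-homotopic, which is a contradiction.

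So $T_{\max}(u_0^s)\le\lambda^\tau<\ve$ for some $s$. Smoothness away from $q$ follows as in the previous proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:1}]
A free boundary disc $\omega$ is weakly conformal. Indeed $\zeta^2\omega_\zeta\cdot\omega_\zeta$ is holomorphic in $\D$, real on $\partial\D$, and zero at the origin.

(a) If the boundary loop of $\alpha$ has degree $d\ne0$, then $E(\alpha)\ge|\int\det\nabla\alpha|=|d||\Omega|$. The Riemann map gives equality with $d=1$. So $W_1=|\Omega|$, and Theorem \ref{t:1} gives the upper bound.

A planar free boundary disc is holomorphic or antiholomorphic. Its boundary loop therefore has nonzero degree, and its energy is at least $|\Omega|$. At a finite singular time the energy lost is a nonempty sum of energies of free boundary discs \cite[Theorem 1.3]{JLZ}. This gives the lower bound.

(b) Let $\Sigma$ be a convex hypersurface as in the statement, with outer normal $\n$. By Blaschke's rolling theorem, $\Sigma$ encloses a ball $B_{1/k_+}(o)$ and lies in a closed ball of radius $1/k_-$ tangent to it at any given point $p$. In particular $p$ is strictly exposed.

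Let $\omega$ be a free boundary disc, and use polar coordinates $(\rho,\vartheta)$ on $\D$. By the maximum principle, Hopf's lemma and conformality, $\omega_\rho=|\omega_\vartheta|\,\n(\omega)\ne0$ on $\partial\D$. Differentiating in $\vartheta$ gives $\partial_\rho\log|\omega_\vartheta|\le k_+|\omega_\vartheta|$ there. We have $|\omega_\vartheta|=\sqrt2\rho|\omega_\zeta|$, and $\log|\omega_\zeta|$ is subharmonic. Hence $\int_{\partial\D}\partial_\rho\log|\omega_\vartheta|\ge2\pi$, and so
\[
2E(\omega)=\int_{\partial\D}(\omega-o)\cdot\omega_\rho\ge\frac1{k_+}\int_{\partial\D}|\omega_\vartheta|\ge\frac{2\pi}{k_+^2}.
\]
Thus $A(p)\ge\pi/k_+^2$.

To bound $W$, consider first the unit sphere $\mathbb S^{n-1}$, a point $p$ on it, and a unit vector $e\perp p$. For unit vectors $s\perp e$, put
\[
\alpha_s(x,y)=p+\max(-p\cdot s,0)\big((x+1)s+ye\big).
\]
These maps have energy at most $\pi$, and their boundary loops lie on the sphere and are based at $p$. The loops cover every point other than $p$ exactly once, so the resulting map $\mathbb S^{n-2}\times\mathbb S^1\to\mathbb S^{n-1}$ has degree $\pm1$. Hence $(\alpha_s)$ is a sweepout.

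Now move this sweepout to the enclosing sphere of radius $1/k_-$. Compose it with the nearest point projection onto the convex body bounded by $\Sigma$, and take harmonic extensions of the boundary values. The projection is $1$-Lipschitz and maps the sphere homeomorphically onto $\Sigma$. Therefore
\[
W\le\pi/k_-^2<2\pi/k_+^2\le2A(p).
\]
A round sphere of higher codimension reduces to this case, since its free boundary discs lie in its affine hull.

In the last case, countably many smooth curves cannot cover the open set of strictly exposed points. By the maximum principle, a free boundary disc can pass through such a point only along its boundary. So $A(p)\ge W$ for some strictly exposed $p$. Since $A(p)>0$, it follows that $A(p)>W/2$.
\end{proof}

\end{document}
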